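\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm_MT}}
\newtheorem*{thmB}{Theorem \ref{thm_NonDense}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qlb}{\overline{\mathbb{Q}_\ell}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
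\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{On the Mumford-Tate conjecture for Hodge generic hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a genus $g\notin\{4,10,16\}$ and a degree $d$. We prove that, among the hyperelliptic Jacobians of dimension $g$ with Hodge group $\Sp_{2g}$ over number fields of degree at most $d$, all but finitely many satisfy the Mumford-Tate conjecture. The proof is unconditional. It combines Runge's method on level covers of the moduli space with a constraint imposed by Frobenius at every prime of bad reduction.
\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field. The Mumford-Tate conjecture asserts that the algebraic group $H_\ell(A)$ attached to the Galois action on $T_\ell A$ is obtained from the Hodge group $H(A)$ by extension of scalars. The behaviour of $H_\ell$ under products was studied by Lombardo \cite{Lombardo}, and Commelin \cite{Commelin} later reduced the conjecture to simple abelian varieties. Among these, the basic case is $H(A)=\Sp_{2g}$, in which we call $A$ \emph{Hodge generic}. The conjecture then predicts that the Galois image is open in $\GSp_{2g}(\widehat{\Z})$.

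Serre \cite{Serre} proved this for $g$ odd and for $g=2,6$. Pink \cite{Pink} proved it whenever $2g$ is neither a $k$-th power nor of the form $\binom{2k}{k}$, with $k\geq 3$ odd. This leaves the infinite sequence
\begin{equation}\label{eq_Genera}
g=4,\ 10,\ 16,\ 32,\ 64,\ 108,\ 126,\ 256,\ 500,\ 512,\ \ldots
\end{equation}
In these dimensions the possible proper subgroups of $\Sp_{2g}$ do occur as Hodge groups, so representation theory cannot exclude them. There are sufficient conditions for openness, for instance a place of toric rank one (Hall \cite{Hall}) or, for a hyperelliptic Jacobian, a defining polynomial with symmetric or alternating Galois group (Zarhin \cite{Zarhin}). In a family over a \emph{curve}, Cadoret and Tamagawa \cite{CT} showed that only finitely many fibres of bounded degree have smaller $\ell$-adic Lie algebra than the generic one. Their proof uses the Mordell and Mordell-Lang theorems. Over a base of higher dimension, Hilbert's irreducibility theorem only confines the exceptions to a thin set.

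We prove finiteness for the whole $(2g-1)$-dimensional family of hyperelliptic curves.

\begin{thmA}
Let $g\geq 2$, $g\notin\{4,10,16\}$, and $d\geq 1$. With finitely many exceptions up to $\Qb$-isomorphism, every hyperelliptic curve of genus $g$ over a number field of degree at most $d$ whose Jacobian $J$ is Hodge generic has the following property: the Mumford-Tate conjecture holds for $J$, and the Galois image is open in $\GSp_{2g}(\widehat{\Z})$.
\end{thmA}

Nothing is assumed about the reduction of the curve, the number of its bad primes, or its Weierstrass points. The theorem applies to every genus in \eqref{eq_Genera} after the first three. It is a finiteness statement: we do not show that the set of exceptions is empty, and the genera $4$, $10$, $16$ escape our argument (remark \ref{rmk_Small}).

We deduce it from a result about arbitrary subvarieties of the moduli space $M=M_{0,2g+2}$ of hyperelliptic curves with ordered Weierstrass points. Call an abelian variety $A/\Qb$ \emph{exceptional} if $\End(A)=\Z$ and $H_\ell(A)\neq\Sp_{2g}$.

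\begin{thmB}
Let $g\notin\{4,10,16\}$, and let $X\subseteq M_{\Qb}$ be an irreducible closed subvariety whose geometric monodromy is Zariski dense in $\Sp_{2g}$. For every $d$, the points of $X(\Qb)$ of degree at most $d$ with exceptional Jacobian are not Zariski dense in $X$.
\end{thmB}

Here is the idea. The height of a point $x\in M(\Qb)$ is controlled by its proximity to the boundary, summed over all places. On the cover of level $\ell^k$ each boundary divisor has many components, and each component carries a label: a line, or an orthogonal decomposition, in $(\Z/\ell^k)^{2g}$. If a lift of $x$ meets a component modulo a prime, Frobenius has to respect its label. But the groups $H_\ell$ of exceptional varieties act generically freely on decompositions, and Frobenius over the prime field is never a scalar. It follows that, at all places together, the lift can approach only a small proportion of the boundary strata. A Runge-type inequality then bounds the height.

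Runge's method was applied to modular curves by Bilu and Parent \cite{BP}, extended to higher dimension by Levin \cite{Levin}, and applied to Siegel varieties by Le Fourn \cite{LeFourn}. Those results require a bound on the number of bad places, which the Frobenius constraint makes unnecessary here.

Section \ref{sect_Prelim} lists the possible groups, and section \ref{sect_Lemmas} contains the group theory and the height inequality. The labels are constructed in section \ref{sect_Boundary}. The two theorems are proved in sections \ref{sect_Proof} and \ref{sect_MT}; the latter also treats products of Jacobians.

\section{Preliminaries}\label{sect_Prelim}

\subsection{Notation}
We regard $\Qb$ as a subfield of $\mathbb{C}$. We fix $g\geq2$ and an odd prime $\ell$, and put $n=2g$. The letter $N$ always denotes a power of $\ell$. Let $V=\Qlb^{\,n}$, with its standard symplectic form $\langle\cdot,\cdot\rangle$. We write $\Sp$ and $\GSp$ for its groups of isometries and similitudes, and $\nu$ for the multiplier. We use the conventions $B_1=A_1$, $B_2=C_2$ and $D_3=A_3$.

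For an abelian variety $A/\Qb$, choose a model over a number field and let $G_\ell(A)$ be the Zariski closure of the Galois image in $\GL(V_\ell A)$. The group $H_\ell(A)=(G_\ell(A)\cap\SL(V_\ell A))^0$ does not depend on the model.

\subsection{Heights}
We use the local heights $\lambda_{Z,w}$ and the height $h_Z$ attached to a closed subscheme $Z$ of a projective variety \cite{Silverman}. They are defined outside $Z$, and $h_Z$ is the usual weighted sum of the $\lambda_{Z,w}$. Up to bounded terms that vanish at almost all places, local heights are nonnegative, increasing in $Z$, and compatible with pullback. They turn products of ideals into sums and intersections of subschemes into minima. If $Z$ is a Cartier divisor, then $h_Z$ is a Weil height for $\cO(Z)$. Where an integral model is given, we take $\lambda_{Z,w}$ to be the valuation of the ideal of $Z$ at the point.

\subsection{Known results on the groups $H_\ell(A)$}

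\begin{theorem}[Faltings, Serre, Larsen-Pink, Pink]\label{thm_Pink}
Let $A/\Qb$ be an abelian variety of dimension $g$ with $\End(A)=\Z$.
\begin{enumerate}
\item For every prime $\ell'$, the group $H_{\ell'}(A)$ is semisimple and acts absolutely irreducibly. Its geometric simple factors are classical and act through minuscule representations \cite[Corollary 5.11]{Pink}.
\item The formal character of $H_{\ell'}(A)$ is independent of $\ell'$ \cite[Corollary 3.8]{Pink}. It determines the set of roots that are short in their simple factor \cite[\S4]{LP90}.
\item For $\ell'$ in a set of density one, the representation is geometrically the external tensor product of $r$ copies of one representation $W$ of a simple group \cite[Theorem 5.13]{Pink}.
\item If $H_{\ell'}(A)=\Sp_{2g}$ for one prime, then this holds for all primes \cite[Theorem 4.3]{LP95}, and the adelic Galois image is open \cite{Serre,CM}.
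\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop_List}
Let $A$ be exceptional of dimension $g\notin\{4,10,16\}$. As a representation of $H=H_\ell(A)_{\Qlb}$, the space $V$ is an external tensor product of one of the following kinds:
\begin{itemize}
\item[(a)] spin representations of groups of type $B_{m_1},\ldots,B_{m_s}$, where $m=\sum m_k\geq6$ and $n=2^m$;
\item[(b)] $r\geq3$ standard representations of groups $\Sp_{2m}$ or $\SO_{2m}$, for one value $m\geq 3$;
\item[(c)] $r$ copies of the representation $\bigwedge^m$ of $\SL_{2m}$, with $r$ odd, $m\geq3$ odd and $(m,r)\neq(3,1)$;
\item[(d)] $r$ half-spin representations of type $D_m$, with $r$ odd, $m\geq 6$, $m\equiv2\pmod4$ and $(m,r)\neq(6,1)$.
\end{itemize}
\end{proposition}

\begin{proof}
In part 3 of theorem \ref{thm_Pink}, $r$ is odd and $W$ is symplectic and minuscule. So $W$ is the spin representation of $B_m$ with $m\equiv1,2\pmod 4$, the standard representation of $C_m$, the $m$-th exterior power for $A_{2m-1}$ with $m$ odd, or a half-spin representation of $D_m$ with $m\equiv 2\pmod 4$. By part 4, the group at $\ell'$ is not $\Sp_{2g}$.

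We pass to the prime $\ell$ using parts 1 and 2. The short roots of $A_m,B_m,C_m,D_m$ form systems of type $A_m,mA_1,D_m,D_m$ respectively, and the weights are the same at $\ell$ and at $\ell'$. This gives the four kinds. In (a) we have $m\geq3$ and $4\nmid m$. The hypothesis on $g$ removes $m=3,5$ in (a), and the pairs indicated in (c) and (d).
\end{proof}

\begin{definition}
A connected semisimple subgroup $H\subset\Sp$ is \emph{small} if $V$ is as in (a)--(d). We denote by $\Hh$ its normalizer in $\GSp$.
\end{definition}

Small subgroups exist only for $g\geq32$, and they form finitely many conjugacy classes. All their weights on $V$ have multiplicity one. By Schur's lemma, $\Hh^0=\Gm H$. The list shows that
\begin{equation}\label{eq_Dim}
\dim H<n-2,\quad\text{unless $H=\Spin_{13}$, in which case $\dim H=78$ and $n=64$.}
\end{equation}
In every case $\dim H<2n-4\leq g(g-1)/2$.

\section{Preliminary lemmas}\label{sect_Lemmas}

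\subsection{Generic stabilizers}
We use the standard method of comparing conjugacy classes with fixed loci, as in \cite{GL}. For a semisimple $t\in\Hh$, let $\kappa(t)$ be the dimension of its conjugacy class in $\Hh/\Gm$, and let $c(t)$ be the codimension of its largest eigenspace in $V$.

\begin{lemma}\label{lemma_Support}
Let $H\neq\Spin_{13}$ be small, and let $t\in\Hh$ be semisimple and not scalar. Then $\kappa(t)<\min(2c(t),n-2)$.
\end{lemma}

\begin{proof}
By \eqref{eq_Dim} we only need $\kappa(t)<2c(t)$. The element $t$ normalizes a Borel subgroup of $H$ and a maximal torus $T$ of it \cite[Theorem 7.5]{Steinberg}.

If $t$ centralizes $T$, then $t\in\Gm T$. Short roots generate the root lattice, so $\alpha(t)\neq1$ for a root $\alpha$ that is short in its factor. The weights moved by the reflection $s_\alpha$ form pairs $\{\omega,\omega-\alpha\}$, on which $t$ takes different values. Hence $2c(t)$ is at least the number of weights moved by $s_\alpha$.

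Otherwise $t$ induces a nontrivial automorphism of the Dynkin diagram and permutes the weight lines. Its eigenvalues on each cycle are distinct, so $2c(t)$ is at least the number of weights moved by $t$. If $t$ sends a simple factor to a different one, then one component of a fixed weight is determined by another, and $t$ moves at least $n/2$ weights. We now go through the list.

(a) A short reflection moves all weights, so $2c(t)\geq n$ in the first case. In the second, $H$ has two isomorphic factors, and it suffices to check that $\dim H=m+2\sum m_k^2<2^{m-1}$. We have $\sum m_k^2\leq(m-2)^2+2$, which is enough for $m\geq7$. For $m=6$, the partitions $(4,1,1)$ and $(3,3)$ give orthogonal representations. All other partitions with a repeated part give $\dim H\leq30$.

(b) At least $n/m=2(2m)^{r-1}$ weights are moved, and this exceeds $rm(2m+1)\geq\dim H$.

(c) In one factor, a reflection moves $2\binom{2m-2}{m-1}$ weights and the graph automorphism moves $\binom{2m}{m}-2^m$. Both numbers are at least $\frac12\binom{2m}{m}$. Moreover $\dim H=r(4m^2-1)<n/2$.

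(d) A reflection moves half of the weights, and the graph automorphism of a factor does not preserve its weights. Moreover $\dim H=rm(2m-1)<n/2$.
\end{proof}

Put $\X_0=\mathbb{P}(V)$. For $1\leq j\leq g/2$, let $\X_j$ be the variety of unordered pairs $\{U,U^\perp\}$ with $U\subset V$ nondegenerate of dimension $2j$. It has dimension $2j(n-2j)\geq 2n-4$. Each $\X_j$ is homogeneous under $\Sp$.

\begin{definition}
Let $H$ be small. We let $\Sigma_0(H)\subset\X_0$ be the common zero locus of the homogeneous $H$-invariant polynomials of positive degree. For $j\geq1$, we let $\Sigma_j(H)\subset\X_j$ be the constructible set of points fixed by some element of $\Hh$ having two distinct eigenvalues.
\end{definition}

\begin{proposition}\label{prop_Generic}
Let $H$ be small and $0\leq j\leq g/2$. Then neither $\Sigma_j(H)$ nor any orbit of $\Hh$ is Zariski dense in $\X_j$.
\end{proposition}

\begin{proof}
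For $j=0$ it is enough to find two algebraically independent homogeneous invariants. Since $H$ is semisimple, its ring of invariants has transcendence degree at least $n-\dim H$. By \eqref{eq_Dim} only $\Spin_{13}$ remains, and there we use an argument of Dadok and Kac \cite{DK}. Identify $\Qlb$ with $\mathbb{C}$, and take unit weight vectors for a Hermitian form invariant under a compact form of $H$. Let $\omega=\frac12(1,1,1,1,1,1)$ and $\omega'=\frac12(1,1,1,-1,-1,-1)$. No two of the weights $\pm\omega,\pm\omega'$ differ by a root, so every vector
\[
v=a(v_\omega+v_{-\omega})+b(v_{\omega'}+v_{-\omega'})
\]
is orthogonal to $\operatorname{Lie}(H)v$. Its orbit is therefore closed \cite{KN}. Thus the invariants of positive degree have no common zero on this plane other than the origin, and two of them are independent.

Now let $j\geq1$. No orbit is dense, because $\dim H<2n-4$. A point of $\Sigma_j(H)$ is fixed by a nontrivial semisimple element of $\Hh/\Gm$, hence by an element $t$ of prime order. Such elements form countably many conjugacy classes, and $\Qlb$ is uncountable. So it suffices to show that the fixed locus of $t$ has codimension greater than $\kappa(t)$ at each of its points $\{U,U^\perp\}$.

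Suppose that $t$ exchanges $U$ and $U^\perp$. Then $\dim U=g$ and $t^2$ is scalar. The nondegenerate form $\langle x,ty\rangle$ is symmetric or alternating, and $U$ is isotropic for it. This is a condition of codimension at least $g(g-1)/2>\dim H$.

Suppose that $t$ preserves $U$, and choose eigenbases of $U$ and $U^\perp$. The tangent space is $\operatorname{Hom}(U,U^\perp)$. So the codimension is the number of pairs of basis vectors, one from each side, with different eigenvalues. If $t$ is scalar on one side, this number is at least $2c(t)$. If not, choose two basis vectors of $U$ with different eigenvalues. They occur in at least $\dim U^\perp$ pairs, and every other basis vector of $U$ occurs in at least one, giving at least $n-2$ pairs. Lemma \ref{lemma_Support} finishes the proof unless $H=\Spin_{13}$.

In that case $t\in\Hh/\Gm=\SO_{13}$. As in case (a) above we have $2c(t)\geq64$, so the codimension is at least $62$. Let $t_1,\ldots,t_6$ be the values at $t$ of the positive short roots. If $t$ has order $2$, then $\kappa(t)\leq42$. If at most three $t_k$ differ from $1$, then $\kappa(t)\leq72-18=54$. We may therefore assume that $t_1,t_2,t_3$ have odd prime order. Up to a common scalar, the eigenvalues of $t$ are the products $\prod_{k\in I}t_k$ for $I\subseteq\{1,\ldots,6\}$. Subsets of $\{1,2,3\}$ with equal products cannot differ in exactly one element. Four such subsets would thus all have the same parity, which forces $t_1^2=1$. Hence every eigenvalue has multiplicity at most $3\cdot8=24$. With $k=\dim U\in[2,32]$, the codimension is at least $k(64-k-23)\geq78>72\geq\kappa(t)$.
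\end{proof}

\begin{remark}\label{rmk_Small}
This proposition is the only reason for our hypothesis on $g$. For $g=4,10,16$ it fails for $\SL_2^3$, $\SL_6$ and $\Spin_{12}$ respectively, which already have a dense orbit on $\mathbb{P}(V)$.
\end{remark}

\subsection{Counting residue classes}

\begin{lemma}\label{lemma_Count}
Let $G\subseteq\GL_{m,\Q_\ell}$ be a connected algebraic group, and let $P\subset G(\Q_\ell)$ be a compact Zariski dense subgroup. Let $(E_s)$ be a constructible family of subsets of $G(\Qlb)$, and let $\eta>0$. There is an open normal subgroup $P'$ of $P$ such that every $E_s$ which is not Zariski dense meets at most a proportion $\eta$ of the cosets of $P'$ in $P$.
\end{lemma}

\begin{proof}
By Noetherian induction on the base of the family, there is $\delta$ such that each non-dense $E_s$ lies in the zero set of a nonzero polynomial function of degree at most $\delta$ on $G$. As we only consider $\Q_\ell$-points, we may take its coefficients in $\Q_\ell$. Up to scalars, these functions form a compact projective space.

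Let $f$ be one of them. Every nonempty open subset of the $\ell$-adic Lie group $P$ is Zariski dense in $G$, so the zeros of $f$ in $P$ form a closed set of Haar measure zero. They lie in a proportion at most $\eta$ of the cosets of some open normal subgroup. On the remaining cosets $|f|$ is bounded below, so the same subgroup works for all functions near $f$. Cover the projective space by finitely many such neighbourhoods and intersect the subgroups.
\end{proof}

\subsection{A Runge-type inequality}
The next lemma is a Liouville inequality obtained by counting sections; compare \cite{Levin,MR}. What matters for us is that $\eta$ does not depend on the cover.

\begin{lemma}\label{lemma_Runge}
Let $Y$ be a normal irreducible projective variety over $\Qb$ of dimension $m\geq1$. Let $L$ be an ample line bundle, $Z\subsetneq Y$ a closed subscheme, and $\varepsilon>0$. There is $\eta>0$ with the following property.

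Let $\pi:Y'\to Y$ be the normalization of $Y$ in a finite Galois extension of its function field, with group $\Delta$. Let $Z'$ be an open and closed subscheme of $\pi^{-1}(Z)$ such that
\[
\#\{\gamma\in\Delta:\gamma z\in Z'\}\leq\eta\,|\Delta|\qquad\text{for all }z\in\pi^{-1}(Z)(\Qb).
\]
Then $h_{Z'}\leq\varepsilon\, h_L\circ\pi+O(1)$ on a dense open subset of $Y'$.
\end{lemma}

\begin{proof}
We may assume that $L$ is very ample, and we also write $L$ for its pullbacks. Choose an integer $a\geq1$ such that $L^a(-E)$ is ample on the blow-up of $Y$ along $Z$, where $E$ is the exceptional divisor. Choose an integer $\mu\geq1/\varepsilon$, and any positive $\eta<(a\mu)^{-m}$.

Let $\mathcal{I}$ and $\mathcal{I}'$ be the ideals of $\pi^{-1}(Z)$ and $Z'$. The blow-up of $\mathcal{I}$ is finite over that of $Z$, so $L^a(-E)$ is ample on it too. By Serre vanishing and \cite[Lemma 5.4.24]{Laz}, we get $H^1(Y',\mathcal{I}^{t}\otimes L^{at})=0$ for large $t$. Hence, for large $k$,
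\[
h^0\big((\cO/\mathcal{I}^{\mu k})\otimes L^k\big)\leq h^0\big((\cO/\mathcal{I}^{\mu k})\otimes L^{a\mu k}\big)\leq h^0(Y',L^{a\mu k}).
\]
The first inequality comes from multiplying by a section that avoids the associated points.

The left-hand side is a sum over the connected components of $\pi^{-1}(Z)$. Components in one $\Delta$-orbit contribute equally, and at most a proportion $\eta$ of each orbit lies in $Z'$. Therefore
\[
h^0\big((\cO/(\mathcal{I}')^{\mu k})\otimes L^k\big)\leq\big(\eta(a\mu)^m+o(1)\big)\,h^0(Y',L^k).
\]
For large $k$ there is thus a nonzero section $f$ of $(\mathcal{I}')^{\mu k}\otimes L^k$. Outside its divisor we have $\mu k\,h_{Z'}\leq h_{\operatorname{div}f}+O(1)=k\,h_L\circ\pi+O(1)$.
\end{proof}

\section{Degenerations of hyperelliptic curves}\label{sect_Boundary}

\subsection{Labelling the boundary}
We work over $\Z[1/2\ell]$. The scheme $M=M_{0,2g+2}$ parametrizes the tuples $(0,1,\infty,a_1,\ldots,a_{2g-1})$ of distinct points of $\mathbb{P}^1$. Let $J\to M$ be the Jacobian of the family
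\[
y^2=t(t-1)(t-a_1)\cdots(t-a_{2g-1}).
\]
The compactification $\Mb=\Mb_{0,2g+2}$ is smooth and projective, and its boundary is a relative strict normal crossings divisor \cite{Knudsen}. The components $D_e$ of the boundary are indexed by the partitions $e$ of the marked points into two parts of size at least $2$. They generate the Picard group \cite{Keel}.

Call $e$ \emph{even} or \emph{odd} according to the parity of its parts. Put $j(e)=0$ if $e$ is even; otherwise let $2j(e)+1$ be the size of the smaller part. We use the usual description of stable limits by admissible double covers \cite[\S4]{CH}. At the generic point of an even $D_e$, the semistable reduction of $J$ has toric rank one. At the generic point of an odd $D_e$, it is a product of principally polarized abelian varieties of dimensions $j(e)$ and $g-j(e)$. At a point of $\Mb$ lying on no even $D_e$, the stable curve is of compact type.

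Let $M(N)\to M$ be the $\GSp_n(\Z/N)$-torsor of symplectic similitudes $\beta:J[N]\to(\Z/N)^n$, where $\gamma$ acts by $\beta\mapsto\gamma\beta$. Let $\Mb(N)$ be the normalization of $\Mb$ in $M(N)$, and let $D_e(N)$ be the scheme-theoretic preimage of $D_e$.

For even $e$, let $\cL_e(N)$ be the set of free rank one direct summands of $(\Z/N)^n$. For odd $e$, let it be the set of unordered orthogonal decompositions into free summands of ranks $2j(e)$ and $n-2j(e)$. The compact space $\cL_e=\varprojlim\cL_e(N)$ is a subset of $\X_{j(e)}$, and $\Sp_n(\Z_\ell)$ acts transitively on it.

Every irreducible component $c$ of $D_e(N)$ dominates $D_e$. We define its \emph{label} in $\cL_e(N)$ using the semistable reduction at the generic point of $c$. For even $e$, the label is the image under $\beta$ of the toric part of $J[N]$. For odd $e$, it is the image of the decomposition of $J[N]$ given by the two factors. Labels are $\GSp_n(\Z/N)$-equivariant and compatible with change of $N$.

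\begin{lemma}\label{lemma_Labels}
\begin{enumerate}
\item The irreducible components of $D_e(N)$ are pairwise disjoint. The label is thus a locally constant function on $D_e(N)$.
\item If $e$ is even and $\gamma\in\GSp_n(\Z/N)$ preserves a component, then $\gamma$ acts on its label as multiplication by $\pm\nu(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The generic points of the boundary have characteristic zero, so the cover is tame. Let $R$ be a strict local ring of $\Mb$, and let $z_1,\ldots,z_s$ be equations of the boundary components in $R$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, each strict localization of $\Mb(N)$ above $R$ is dominated by a Kummer cover $R[z_1^{1/m},\ldots,z_s^{1/m}]$. In this regular local ring each $z_k$ has only one prime divisor. This proves 1.

The stabilizer of a component is the image of a decomposition group of $D_e$ in the absolute Galois group of $\Q(M)$. This group acts by $\pm1$ on the character group of the torus of rank one. So it acts on the toric part of $J[N]$ by the cyclotomic character up to sign. Its multiplier is the cyclotomic character, and 2 follows.
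\end{proof}

\subsection{The action of Frobenius}
A \emph{framed point} is a pair $\tilde x=(x,\beta)$, where $x\in M(\Qb)$ and $\beta:T_\ell J_x\to\Z_\ell^n$ is a symplectic similitude. Equivalently, it is a point of $\varprojlim M(N)(\Qb)$. We put $H_{\tilde x}=\beta H_\ell(J_x)\beta^{-1}\subseteq\Sp$.

Let $w\nmid2\ell$ be a finite place of $\Qb$, with valuation ring $\cO_w$. Then $\tilde x$ extends to $\cO_w$-points of all the $\Mb(N)$. We say that $x$ \emph{meets $D_e$ at $w$} if its reduction lies on $D_e$. In that case lemma \ref{lemma_Labels} attaches to the reductions of $\tilde x$ an $\ell$-adic label $u_{e,w}(\tilde x)\in\cL_e$.

\begin{lemma}\label{lemma_Frob}
Let $\tilde x=(x,\beta)$ be a framed point such that $x$ meets $D_e$ at $w$.
\begin{enumerate}
\item Let $\sigma\in\Gal(\Qb/\Q)$ fix $w$, and let $\tilde x'=(\sigma x,\beta')$ be any framing of $\sigma x$. Put $\rho=\beta'\circ\sigma\circ\beta^{-1}\in\GSp_n(\Z_\ell)$. Then
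\[
\lambda_{D_e,w}(\sigma x)=\lambda_{D_e,w}(x),\qquad u_{e,w}(\tilde x')=\rho\,u_{e,w}(\tilde x),\qquad H_{\tilde x'}=\rho H_{\tilde x}\rho^{-1}.
\]
\item Suppose that $H=H_{\tilde x}$ is small and that $x$ meets some even divisor at $w$. Then $u_{e,w}(\tilde x)\in\Sigma_{j(e)}(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $\tilde x$ and $\sigma\tilde x=(\sigma x,\beta\sigma^{-1})$ differ by an automorphism of $\cO_w$. So they reduce to the same point of the scheme $\Mb(N)$, and they have the same local heights and labels. Since $\tilde x'=\rho\cdot\sigma\tilde x$, the first two formulas follow. The third is transport of structure.

For 2, let $\sigma$ be a Frobenius element at $w$ over $\Q(x)$, and take $\tilde x'=\tilde x$. Then $\rho\in\Hh$, and $\nu(\rho)=q$ is the order of the residue field. The element $\rho$ fixes the reduction of $\tilde x$ in every $\Mb(N)$, hence preserves the components through it and their labels. By lemma \ref{lemma_Labels}, it acts by $\pm q$ on the line attached to any even divisor that $x$ meets. Being a similitude, it also has the eigenvalue $\pm1$. This proves the claim for odd $e$.

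Finally, some power $\rho^k$ with $k\geq1$ equals $zh$, with $h\in H$ and $z^2=q^k$. On each of the lines above, $h$ acts by $\pm z$, which is not a root of unity. Every homogeneous invariant of positive degree therefore vanishes on that line. This proves the claim for even $e$.
\end{proof}

\section{Exceptional points of bounded degree}\label{sect_Proof}

By the geometric monodromy of a subvariety $X\subseteq M_{\Qb}$ we mean the image of the absolute Galois group of $\Qb(X)$ acting on $T_\ell J$.

\begin{theorem}\label{thm_NonDense}
Let $g\notin\{4,10,16\}$, and let $X\subseteq M_{\Qb}$ be an irreducible closed subvariety whose geometric monodromy is Zariski dense in $\Sp_{2g}$. For every $d$, the points of $X(\Qb)$ of degree at most $d$ with exceptional Jacobian are not Zariski dense in $X$.
\end{theorem}

The proof occupies this section. We argue by contradiction, and we may suppose that the exceptional points of degree exactly $d$ are dense. Frobenius over $\Q(x)$ can be a scalar at a supersingular place. We therefore use Frobenius over $\Q$, which forces us to consider all conjugates of $x$ at once.

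\subsection{The variety of conjugates}
To each of our points $x$ attach the tuple $\bx=(x_1,\ldots,x_d)$ of its conjugates, with $x_1=x$. Choose an irreducible component of the closure of these tuples in $\Mb^d_{\Qb}$ that dominates $X$, and let $Y$ be its normalization. We obtain a Zariski dense set $\mathcal{E}\subset Y(\Qb)$ of points lying over such tuples, and we denote them again by $\bx$. Note that $\dim Y\geq\dim X\geq1$.

Let $J_1,\ldots,J_d$ be the pullbacks of $J$ to $F=\Qb(Y)$. Framings of these over $\overline F$ give a representation $\Gal(\overline F/F)\to\Sp_n(\Z_\ell)^d$. Let $\Pi$ be its image, $G$ the identity component of the Zariski closure of $\Pi$, and $P=\Pi\cap G$. The first projection of $\Pi$ has finite index in the monodromy of $X$. Hence $G$ maps onto the first factor $\Sp$. Since $\mathfrak{sp}_n$ is simple, the first projection of $\Pi$ is open in $\Sp_n(\Z_\ell)$.

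Let $Y(N)$ be the normalization of $Y$ in the field cut out by this representation modulo $N$. There are compatible $\Pi$-equivariant morphisms $Y(N)\to\Mb(N)^d$. Lift each $\bx\in\mathcal{E}$ to a point $\tilde\bx$ of $\varprojlim Y(N)(\Qb)$. This gives framings $\tilde x_i$ of the $x_i$. The groups $H_i=H_{\tilde x_i}$ depend on $\bx$, and they are small by proposition \ref{prop_List}.

Call an index $i$ \emph{linked} if $J_i$ and $J_1$ are isogenous over $\overline F$.

\begin{lemma}\label{lemma_Linked}
If $i$ is not linked, the image of $G$ in $\Sp\times\Sp$ under $(\pr_1,\pr_i)$ contains $\Sp\times1$.

If $i$ is linked, there are $\varphi_i\in\GSp_n(\Q_\ell)$ and an integer $b_i\geq1$ with the following properties. We have $\varphi_i\gamma_i=\gamma_1\varphi_i$ for all $\gamma\in G$. For every $\bx\in\mathcal{E}$, the matrix $\varphi_i$ represents an isogeny $J_{x_i}\to J_{x_1}$ of degree $b_i$ in the chosen framings. In particular $\varphi_iH_i\varphi_i^{-1}=H_1$.
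\end{lemma}

\begin{proof}
Suppose that the image does not contain $\Sp\times1$. Its Lie algebra then injects into the second factor and surjects onto the first, so it is the graph of an automorphism of $\mathfrak{sp}_n$. Hence the $G$-equivariant maps $V_\ell J_i\to V_\ell J_1$ form a line, spanned by a similitude. Choose a model of $Y\to\Mb^d$ over a number field. The absolute Galois group of its function field normalizes $G$, so it acts on this line by a character. Both multipliers are cyclotomic, so the character has order at most $2$. By Faltings' theorem over finitely generated fields \cite{FW}, the index $i$ is linked.

If $i$ is linked, an isogeny $J_i\to J_1$ is defined over the function field of $Y(\ell)$ \cite{Silverberg}. It extends over the normal open subset of $Y(\ell)$ above $M^d$ \cite[I.2.7]{FC}. Let $b_i$ be its degree and $\varphi_i$ its matrix. Both are constant, since the $Y(N)$ are irreducible. The matrix intertwines an open subgroup of $\Pi$, hence $G$, and it is therefore a similitude.
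\end{proof}

We take $\varphi_1=1$ and $b_1=1$.

Let $Z_{e,i}\subsetneq Y$ be the pullback of $\pr_1^{-1}(D_e)\cap\pr_i^{-1}(D_e)$. On its preimage in $Y(N)$, the first and $i$-th labels define a locally constant equivariant function with values in $\cL_e(N)^2$. For $i\neq1$, let $\Omega_{e,i}\subseteq\cL_e^2$ be the set of pairs of labels of the points of $\varprojlim Y(N)(\Qb)$ above $Z_{e,i}$. Let $\Omega_{e,1}$ be the diagonal of $\cL_e^2$.

\begin{lemma}\label{lemma_Omega}
Each $\Omega_{e,i}$ is a finite union of $\Pi$-orbits. Moreover, there is a finite set $S$ of places of $\Q$, containing $\infty$, $2$ and $\ell$, with the following property. If $\bx\in\mathcal{E}$, and if $x_1$ and $x_i$ meet $D_e$ at a place $w$ not above $S$, then
\[
\big(u_{e,w}(\tilde x_1),u_{e,w}(\tilde x_i)\big)\in\Omega_{e,i}.
\]
\end{lemma}

\begin{proof}
For $i=1$ this follows from the openness of the first projection of $\Pi$. Let $i\neq1$. As $Y$ is normal, $\Pi$ is transitive on the fibres of $Y(N)\to Y$. So the $\Pi$-orbit of the pair of labels modulo $N$ is constant on each connected component of $Z_{e,i}$. By compactness, each connected component contributes a single orbit to $\Omega_{e,i}$.

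Spread out $Y\to\Mb^d$ over a ring of $S$-integers. For $S$ large we obtain a flat projective model with geometrically normal fibres, in which the $Z_{e,i}$ are flat. Its base change $\mathcal{Y}$ to $\cO_w$ is a normal integral scheme. The normalization $\mathcal{Y}(N)$ of $\mathcal{Y}$ in $Y(N)$ maps to $\Mb(N)^d$, and $\Pi$ is transitive on the fibres of $\mathcal{Y}(N)\to\mathcal{Y}$.

By flatness, $\bx$ has the same reduction as some $z\in Z_{e,i}(\Qb)$. By transitivity, some lift of $z$ has the same reduction in $\mathcal{Y}(N)$ as $\tilde\bx$. Since labels are locally constant, our pair is congruent modulo every $N$ to an element of the closed set $\Omega_{e,i}$. Hence it belongs to that set.
\end{proof}

We enlarge $S$ so that it contains the primes dividing the $b_i$, and put $B=d\,|S|$.

\subsection{Admissible labels}
Fix $\bx\in\mathcal{E}$. For each $e$ we allow $B$ auxiliary labels $v_{e,1},\ldots,v_{e,B}\in\cL_e$. They will be chosen at the end, to account for the places above $S$. Define constructible sets $\mathcal{A}_{e,i}\subseteq\X_{j(e)}^2$ as follows.
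\begin{itemize}
\item $\mathcal{A}_{e,1}$ consists of the pairs $(u,u)$ with $u\in\Sigma_{j(e)}(H_1)\cup\bigcup_k\Hh_1v_{e,k}$.
\item For $i\neq1$ and $e$ even, $\mathcal{A}_{e,i}$ is empty.
\item For $i\neq1$ and $e$ odd, $\mathcal{A}_{e,i}$ consists of the pairs $(u,u')$ for which some $\rho\in\GSp$ satisfies $\rho H_1\rho^{-1}=H_i$ and $\rho u=u'$. If $i$ is linked, we require in addition that $\varphi_iu'\neq u$.
\end{itemize}

The next two lemmas show that these sets account for all places outside $S$, and that they are sparse.

\begin{lemma}\label{lemma_Admissible}
Suppose that $x_1$ meets $D_e$ at a place $w$ above a prime $p\notin S$. Then there is an index $i$ such that $\lambda_{D_e,w}(x_i)=\lambda_{D_e,w}(x_1)$ and
\[
\big(u_{e,w}(\tilde x_1),u_{e,w}(\tilde x_i)\big)\in\mathcal{A}_{e,i}\cap\Omega_{e,i}.
\]
\end{lemma}

\begin{proof}
Membership in $\Omega_{e,i}$ follows from lemma \ref{lemma_Omega}. If $x_1$ meets an even divisor at $w$, take $i=1$ and apply part 2 of lemma \ref{lemma_Frob}. Otherwise $e$ is odd, and $J_{x_1}$ reduces at $w$ to an abelian variety $A_0$ over $\overline{\mathbb{F}}_p$.

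Let $\sigma\in\Gal(\Qb/\Q)$ be a Frobenius element at $w$, and write $\sigma x_1=x_i$. Let $u,u'$ be the two labels. Lemma \ref{lemma_Frob} gives the equality of local heights, and an element $\rho$ with $\rho u=u'$ and $\rho H_1\rho^{-1}=H_i$. If $i$ is not linked, or if $\varphi_iu'\neq u$, then $i\neq1$ and we are done.

In the remaining case $t=\varphi_i\rho$ lies in $\Hh_1$ and fixes $u$. The reduction of $J_{x_i}$ is $A_0^{(p)}$, and the map induced by $\sigma$ on Tate modules is that of the relative Frobenius $A_0\to A_0^{(p)}$. So $t$ is the matrix of an endomorphism of $A_0$ of degree $b_ip^g$. If $t$ had a single eigenvalue $a$, then $a$ would be rational, since the trace of $t$ is. But then $a^{2g}=b_ip^g$, which is impossible because $p\nmid b_i$. Hence $u\in\Sigma_{j(e)}(H_1)$, and the index $1$ has the required property.
\end{proof}

\begin{lemma}\label{lemma_Sparse}
For every $\bx\in\mathcal{E}$, every choice of auxiliary labels and every $(u,u')\in\Omega_{e,i}$, the set
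\[
E(u,u')=\{\gamma\in G(\Qlb):(\gamma_1u,\gamma_iu')\in\mathcal{A}_{e,i}\}
\]
is not Zariski dense in $G$.
\end{lemma}

\begin{proof}
For $i=1$ this is proposition \ref{prop_Generic}, since $G$ acts transitively on $\X_{j(e)}$ through its first projection. We may now assume that $i\neq1$ and that $e$ is odd.

Suppose that $i$ is not linked. Then the image of $G$ in $\Sp\times\Sp$ is of the form $\Sp\times G'$. For fixed $\gamma_i$, the condition confines $\gamma_1u$ to one orbit of $\Hh_1$, which is not dense. So $E(u,u')$ is not dense.

Suppose that $i$ is linked, and put $u''=\varphi_iu'$. If $u''=u$, the set is empty. Otherwise the condition says that $\gamma_1u''\in\Hh_1\gamma_1u$. By proposition \ref{prop_Generic} and Rosenlicht's theorem, there is a nonconstant $\Hh_1$-invariant rational function $\theta$ on $\X_{j(e)}$. If $E(u,u')$ were dense, then $\theta(\gamma u)=\theta(\gamma u'')$ as rational functions of $\gamma\in\Sp$. This function would be right invariant under the stabilizers of both $u$ and $u''$. The stabilizer of $\{U,U^\perp\}$ has Lie algebra $\mathfrak{sp}(U)\oplus\mathfrak{sp}(U^\perp)$. This subalgebra determines the decomposition, and it is maximal because the quotient $U\otimes U^\perp$ is irreducible. The two stabilizers therefore generate $\Sp$. So $\theta$ is constant, a contradiction.
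\end{proof}

\subsection{End of the proof}
Let $L$ be an ample line bundle on $\Mb_\Q$, and let $L_Y$ be the pullback to $Y$ of $L\boxtimes\cdots\boxtimes L$. It is ample, and $h_{L_Y}(\bx)=d\,h_L(x_1)+O(1)$ on $\mathcal{E}$. The $D_e$ generate the Picard group, and their heights are bounded below on $M$. So there is a constant $C_0>0$ with
\begin{equation}\label{eq_Boundary}
h_L\leq C_0\sum_eh_{D_e}+O(1)\qquad\text{on }M(\Qb).
\end{equation}
Let $C_1$ be the number of divisors $D_e$, and put $\varepsilon=1/(2C_0C_1d^2)$. Choose $\eta$ as in lemma \ref{lemma_Runge} for $Y$, $L_Y$, $\varepsilon$ and all the $Z_{e,i}$.

\medskip
\noindent\emph{Choice of the level.} Small groups form finitely many conjugacy classes, and $B$ is fixed. So all the sets of lemma \ref{lemma_Sparse} belong to one constructible family. Let $P'\subseteq P$ be the subgroup given by lemma \ref{lemma_Count} for this family and $\eta$. Each $\Omega_{e,i}$ is a disjoint union of finitely many compact $P'$-orbits. We can therefore fix $N$ such that elements of $\Omega_{e,i}$ that are congruent modulo $N$ lie in the same $P'$-orbit. This $N$ depends neither on $\bx$ nor on the auxiliary labels.

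\medskip
\noindent\emph{Choice of the auxiliary labels.} View the components $c$ of $D_e(N)$ as open subschemes of it. They are disjoint Cartier divisors on $\Mb(N)$ whose sum is the pullback of $D_e$. Choose Galois equivariant local heights for them, given by the integral model at the places not above $S$. By disjointness, for every place $w$ above $S$ there is a component $c$ with
\begin{equation}\label{eq_Near}
\lambda_{D_e,w}(x_1)\leq\lambda_{c,w}(\tilde x_1)+O(1).
\end{equation}
Here and below the $O(1)$ does not depend on $\bx$. Let $\sigma\in\Gal(\Qb/\Q(x_1))$ have matrix $\rho\in\Hh_1$ in the framing $\tilde x_1$. Then $\sigma\tilde x_1=\rho^{-1}\tilde x_1$. So if \eqref{eq_Near} holds for $(w,c)$, it holds for $(\sigma w,\rho c)$, after a uniform change of the constant. The places of $\Qb$ above $S$ form at most $B$ orbits under $\Gal(\Qb/\Q(x_1))$. For one place in each orbit choose such a component $c$, and take as auxiliary label a lift to $\cL_e$ of the label of $c$.

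\medskip
\noindent\emph{The subschemes $Z'_{e,i}$.} Let $Z'_{e,i}\subset Y(N)$ be the pullback of the disjoint union of the subschemes $\pr_1^{-1}(c)\cap\pr_i^{-1}(c')$, where $(c,c')$ runs over the pairs of components of $D_e(N)$ whose labels are the reduction of an element of $\mathcal{A}_{e,i}\cap\Omega_{e,i}$. It is open and closed in the preimage of $Z_{e,i}$. There are finitely many possibilities for these collections of pairs. After replacing $\mathcal{E}$ by a Zariski dense subset, we may assume that they do not depend on $\bx$.

We check the hypothesis of lemma \ref{lemma_Runge}. Let $z\in Y(N)(\Qb)$ lie above $Z_{e,i}$. Its pair of labels is the reduction of some $o\in\Omega_{e,i}$. Fix $\delta\in\Pi$, and let $\gamma\in P$ satisfy $\gamma\delta z\in Z'_{e,i}$. By the choice of $N$, there is $\gamma'\in P'$ with $\gamma'\gamma\delta o\in\mathcal{A}_{e,i}$. In other words, the coset $P'\gamma$ meets $E(\delta o)$. By lemmas \ref{lemma_Sparse} and \ref{lemma_Count}, such $\gamma$ form at most a proportion $\eta$ of $P$. This holds for each coset $P\delta$, so at most a proportion $\eta$ of $\Pi$ sends $z$ into $Z'_{e,i}$. Lemma \ref{lemma_Runge} now gives
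\begin{equation}\label{eq_Upper}
h_{Z'_{e,i}}(\tilde\bx)\leq\varepsilon d\,h_L(x_1)+O(1)
\end{equation}
for all $\bx\in\mathcal{E}$ outside a proper closed subset of $Y$.

\medskip
\noindent\emph{The height bound.} At a place $w$ not above $S$, lemma \ref{lemma_Admissible} gives
\[
\lambda_{D_e,w}(x_1)\leq\sum_{i=1}^d\lambda_{Z'_{e,i},w}(\tilde\bx).
\]
Indeed, if the left side is nonzero, take $i$ as in that lemma. Then $\tilde x_1$ and $\tilde x_i$ reduce to components $c$ and $c'$ occurring in $Z'_{e,i}$, and both $\lambda_{c,w}(\tilde x_1)$ and $\lambda_{c',w}(\tilde x_i)$ equal the left side. At a place above $S$, the same inequality holds up to $O(1)$, by \eqref{eq_Near} and the choice of the auxiliary labels. Summing over all places, we obtain
\[
h_{D_e}(x_1)\leq\sum_{i=1}^dh_{Z'_{e,i}}(\tilde\bx)+O(1).
\]
Together with \eqref{eq_Boundary} and \eqref{eq_Upper}, this yields
\[
h_L(x_1)\leq C_0C_1d^2\varepsilon\,h_L(x_1)+O(1)=\tfrac12h_L(x_1)+O(1)
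\]
on a Zariski dense subset of $\mathcal{E}$. The points $x_1$ in question have degree $d$ and bounded height, so by Northcott's theorem this subset is finite. This contradicts $\dim Y\geq1$ and proves theorem \ref{thm_NonDense}. \qed

\section{The Mumford-Tate conjecture}\label{sect_MT}

\begin{theorem}\label{thm_MT}
Let $g\geq 2$, $g\notin\{4,10,16\}$, and $d\geq 1$. With finitely many exceptions up to $\Qb$-isomorphism, every hyperelliptic curve of genus $g$ over a number field of degree at most $d$ whose Jacobian $J$ is Hodge generic has the following property: the Mumford-Tate conjecture holds for $J$, and the Galois image is open in $\GSp_{2g}(\widehat{\Z})$.
\end{theorem}

\begin{proof}
A Hodge generic Jacobian has endomorphism ring $\Z$. By part 4 of theorem \ref{thm_Pink}, the conclusion holds for it unless it is exceptional. Ordering the Weierstrass points of the curve gives a point of $M$ of degree at most $(2g+2)!\,d$.

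Suppose that infinitely many such points are both exceptional and Hodge generic. They are then dense in some irreducible subvariety $X\subseteq M_{\Qb}$ of positive dimension. The variation of Hodge structure on the smooth locus of $X(\mathbb{C})$ has generic Hodge group $\Sp_{2g}$. Its connected algebraic monodromy group is normal in $\Sp_{2g}$ \cite[Theorem 1]{Andre}. If it were trivial, the period map would be constant by the theorem of the fixed part, contrary to Torelli's theorem. So the monodromy of $X$ is Zariski dense, which contradicts theorem \ref{thm_NonDense}.
\end{proof}

Combined with the product criterion of \cite{Lombardo}, this also describes the nonsimple varieties built from these Jacobians.

\begin{corollary}
Let $J_1,\ldots,J_s$ be Hodge generic Jacobians of hyperelliptic curves of genera $g_i\notin\{4,10,16\}$ over number fields of degree at most $d$. Assume that they are pairwise non-isogenous over $\Qb$, and that none of the curves is among the finitely many exceptions of theorem \ref{thm_MT}. Let $A/\Qb$ be isogenous to $\prod_iJ_i^{k_i}$, with all $k_i\geq1$. Then $H_\ell(A)\cong\prod_i\Sp_{2g_i}$ for every prime $\ell$, and the Mumford-Tate and Tate conjectures hold for $A$.
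\end{corollary}

\begin{proof}
Each $H_\ell(J_i)$ is a symplectic group in its standard representation. The product decomposition follows by induction from \cite[Theorem 4.1]{Lombardo}, and the Mumford-Tate conjecture from \cite[Lemma 3.6]{Lombardo}. By the invariant theory of the symplectic group, the ring of Tate classes of $A$ is generated in degree two. In that degree it is spanned by divisor classes, by Faltings' theorem \cite{FW}.
\end{proof}

\end{document}
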